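# Howe duality and functoriality for the archimedean theta correspondences of $G_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Howe duality over $\mathbb R$ and $\mathbb C$ for the split exceptional dual pairs $G_2\times \mathrm{PGSp}_6$ and $G_2\times(\mathrm{PGL}_3\rtimes\mathbb Z/2)$. For the first pair we determine the correspondence completely: every irreducible representation of $G_2$ has a nonzero lift, and the lift realizes Langlands functoriality for $G_2(\mathbb C)\subset \mathrm{Spin}_7(\mathbb C)$.

## 1. Introduction

Let $F=\mathbb R$ or $\mathbb C$, and let $G=G_2(F)$ be split. Let $G'$ be $\mathrm{PGSp}_6(F)$ or $\mathrm{PGL}_3(F)\rtimes\mathbb Z/2$. Then $G\times G'$ is a dual pair in the automorphism group of the split Lie algebra of type $E_n$ over $F$, with $n=7$ or $6$ respectively. We call this case $(n,F)$.

Let $\Omega$ be the Harish-Chandra module of the spherical minimal representation. We extend it to the disconnected groups so that their maximal compact subgroups fix the spherical vector. All representations below are $(\mathfrak g,K)$-modules.

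For an irreducible representation $\pi$ of either member, the maximal $\pi$-isotypic quotient of $\Omega$ has the form $\pi\boxtimes\Theta(\pi)$. *Howe duality* asserts that $\Theta(\pi)$ has finite length and at most one irreducible quotient.

### Previous results

Howe proved this for classical archimedean dual pairs [H]. Gan and Savin proved it for our two pairs over $p$-adic fields [GS]. For our pairs over $\mathbb R$, the following was known.

- Infinitesimal characters correspond (Huang–Pandžić–Savin [HPS], Li [Li2]).
- Li [Li1] matched families of discrete series, including quaternionic ones, in the $L^2$-spectrum. This is part of a conjecture of Gross; see [CLR, §6].
- Loke and Savin matched the minimal types of principal series [LS1] and proved Howe duality for spherical representations [LS2].
- Loke and Savin proved that all big theta lifts have finite length [LS3].

Savin has since settled the question for split real pairs with a member $\mathrm{SL}_2$ or $\mathrm{PGL}_2$ [S1, S2]. For $\mathrm{PGL}_2\times F_4$, duality fails at one representation. Non-split pairs with a member of real rank one are studied in [BLS].

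### New results

Let $K,K'$ be the complexified maximal compact subgroups of $G,G'$. In §2 we define the degree of a $K$-type and an explicit injection $\sigma\mapsto\tau(\sigma)$ from $K$-types to $K'$-types. It is only partially defined in case $(6,\mathbb R)$.

**Theorem A.** *The following hold in all four cases.*

1. *Let $\pi$ be an irreducible representation of $G$ or of $G'$. Then $\Theta(\pi)$ has finite length. If it is nonzero, it has a unique irreducible quotient $\theta(\pi)$, which occurs only once as a composition factor. Thus the correspondence is one-to-one and $\dim\operatorname{Hom}(\Omega,\pi\boxtimes\pi')\le1$.*
2. *Let $\pi$ be an irreducible representation of $G$ with $\Theta(\pi)\neq0$, and let $\sigma$ be a $K$-type of minimal degree in $\pi$. Then $\tau(\sigma)$ is defined, its isotypic component generates $\Theta(\pi)$, and*
$$[\Theta(\pi):\tau(\sigma)]=[\theta(\pi):\tau(\sigma)]=[\pi:\sigma].$$

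Together with [GS], this gives Howe duality for both pairs over every local field of characteristic zero.

**Theorem B.** *Let $G'=\mathrm{PGSp}_6(F)$, and let $\iota:G_2(\mathbb C)\to\mathrm{Spin}_7(\mathbb C)$ be the inclusion of dual groups. Let $\pi$ be any irreducible representation of $G$, with Langlands parameter $\phi$. Then $\theta(\pi)\ne0$, and its parameter is $\iota\circ\phi$. If $\sigma$ is a lowest $K$-type of $\pi$, then $\tau(\sigma)$ is a lowest $K'$-type of $\theta(\pi)$.*

These properties determine $\theta(\pi)$. In particular, tempered representations lift to tempered representations, and all discrete series lift to discrete series.

The one-to-one property and the multiplicity bound pass to smooth globalizations by density. We do not address automatic continuity or the pair $G_2\times F_4$.

### Method

The proof of Theorem A follows Howe's strategy of degrees and joint harmonics [H]. We apply it to linear sections of $\operatorname{gr}\Omega$, as in [LS3, S1, S2]. Howe's see-saw pairs have no counterpart here. They are replaced by quadratic and cubic equations of the minimal orbit (§§3–4).

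For Theorem B, an identity modulo the Joseph ideal (§6) makes the correspondence compatible with translation functors. This propagates the spherical case to all representations.

## 2. Notation

Let $V$ be the space of complex octonions of trace zero, with product $uv=-(u,v)+u\times v$. Let $W$ be a six-dimensional symplectic space, and $J$ the space of traceless self-adjoint operators on $W$. Tits' construction gives
$$\mathfrak e_7=\mathfrak g\oplus\mathfrak s\oplus\mathfrak m,\qquad \mathfrak g=\mathfrak g_2,\quad \mathfrak s=\mathfrak{sp}(W),\quad \mathfrak m=V\otimes J .$$
For an operator $N$ on $W$, put $N(w,w')=\langle Nw,w'\rangle$. This form is symmetric for $N\in\mathfrak s$ and alternating for $N\in J$.

Fix a polarization $W=L\oplus L^*$. Then $J=J_0\oplus J_1$, with $J_0\cong\mathfrak{sl}(L)$ and $J_1\cong\Lambda^2L\oplus\Lambda^2L^*$. The derived algebra of the centralizer of the centre of $\mathrm{GL}(L)$ is
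$$\mathfrak e_6=\mathfrak g\oplus\mathfrak{sl}(L)\oplus (V\otimes J_0).$$

Write the noncompact part of the complexified Cartan decomposition of the ambient algebra as $\mathfrak p\oplus\mathfrak p'\oplus\mathfrak q$, where $\mathfrak p,\mathfrak p'$ belong to $G,G'$. We regard it as a subspace of $\mathfrak e_7$, as follows.

**The field $\mathbb C$.** The subspace is $\mathfrak e_n$, and $K=G_2$. Put $J^+=J$ for $n=7$ and $J^+=J_0$ for $n=6$.

Let $u_1,u_2\in V$ have the two highest weights $\mu_1,\mu_2$. All products $u_iu_j$ vanish. The $K$-types are the $\sigma_\lambda$ of highest weight $\lambda_1\mu_1+\lambda_2\mu_2$, where $\lambda_1\ge\lambda_2\ge0$. Put
$$\deg\sigma_\lambda=\lambda_1+\lambda_2 .$$

**The field $\mathbb R$.** Here $K=(\mathrm{SL}_2^{\rm long}\times \mathrm{SL}_2^{\rm short})/\pm1$. Its types are $(p,q)=S^p\boxtimes S^q$ with $p\equiv q \pmod 2$. Put
$$\deg(p,q)=\max\bigl(p,\tfrac{p+q}2\bigr).$$
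The Cartan involution has eigenspaces $V^+=(0,2)$ and $V^-=(1,1)$ on $V$. It acts on the second factor of $\mathfrak m$ by an involution $\vartheta$ with eigenspaces $J^\pm$. For $n=7$ these are $J^+=J_0$ and $J^-=J_1$. For $n=6$ they are the symmetric and the skew matrices in $J_0$. In both cases
$$\mathfrak q=(V^+\otimes J^-)\oplus (V^-\otimes J^+).$$

**The map $\tau$** is defined by the following table of highest weights.

| case | $K'$ | $\sigma$ | $\tau(\sigma)$ |
|---|---|---|---|
| $(7,\mathbb C)$ | $\mathrm{PGSp}_6$ | $\sigma_\lambda$ | $(\lambda_1+\lambda_2,\lambda_1,\lambda_2)$ |
| $(6,\mathbb C)$ | $\mathrm{PGL}_3\rtimes\mathbb Z/2$ | $\sigma_\lambda$ | $(\lambda_1,\lambda_2,-\lambda_1-\lambda_2)$ |
| $(7,\mathbb R)$ | $(\mathrm{GL}_3/\pm1)\rtimes\mathbb Z/2$ | $(p,q)$ | $\bigl(\frac{p+q}2,\frac{\lvert p-q\rvert}2,-p\bigr)$ |
| $(6,\mathbb R)$ | $\mathrm{SO}_3\times\langle\vartheta\rangle$ | $(d,d)$; $(d,d-2)$; $(d-1,d+1)$ | $[2d]^+$; $[2d-1]^+$; $[2d-1]^-$ |

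In the middle rows, $\tau(\sigma)$ is induced from the identity component unless its weight is $(d,0,-d)$. In that case it is the extension occurring in $S^d(J_0)$.

In the last row, $[k]^\pm$ has dimension $2k+1$ and $\vartheta$ acts by $\pm1$. For other $\sigma$, $\tau(\sigma)$ is undefined.

**The graded module.** Filter $\Omega$ by applying the PBW filtration to the spherical vector, and put $R=\operatorname{gr}\Omega$. Let $O\subset\mathfrak e_7$ be the minimal orbit and $\mathcal R=\mathbb C[\overline O]=S(\mathfrak e_7)/I$.

The annihilator of $\Omega$ is the Joseph ideal (in each simple factor), whose symbols define the minimal orbit. The minimal orbit of $\mathfrak e_6$ lies in $O$. Hence in all four cases $R$ is a quotient of the restriction of $\mathcal R$ to $\mathfrak p\oplus\mathfrak p'\oplus\mathfrak q$; compare [LS3, §4].

## 3. Equations of the minimal orbit

Write the generic point of $\overline O$ as $(A,B,X)\in\mathfrak g\oplus\mathfrak s\oplus\mathfrak m$. Contracting $X$ with $u\in V$ gives a matrix $X_u\in J\otimes\mathcal R$. Contracting with $a\in J$ gives an octonion $X^a\in V\otimes\mathcal R$. In this section irreducible modules are denoted by their dimensions.

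Let $C=\sum t_i^2$ and $C'=\sum t_j'^2$ be the Casimir elements of $\mathfrak g$ and $\mathfrak s$, normalized so that short roots have square length $2$. Then $C=12,24,28$ on $7,14,27$, and $C'=12,16,24,28$ on $14,21,70,90$. So $\Delta=\sum t_i\otimes t_i$ and $\Delta'=\sum t'_j\otimes t'_j$ have the following eigenvalues:
$$\begin{array}{ll}
S^2V=27+1:\quad 2,\,-12; &\quad S^2J=90+14+1:\quad 2,\,-6,\,-12;\\
\Lambda^2V=14+7:\quad 0,\,-6; &\quad \Lambda^2J=70+21:\quad 0,\,-4 .
\end{array}$$
The complement of $S^2\mathfrak m$ in $S^2\mathfrak e_7$ is the sum of
$$\begin{gathered}S^2\mathfrak g=(1+27+77,\,1),\qquad S^2\mathfrak s=(1,\,1+14+90+126),\qquad \mathfrak g\mathfrak s=(14,21),\\ \mathfrak g\mathfrak m=(7+27+64,\,14),\qquad \mathfrak s\mathfrak m=(7,\,14+21+70+189).\end{gathered}\tag{1}$$

**Lemma 3.1.** *The following hold in $\mathcal R$.*

(a) *$C=C'$, and the components $(7,14)$ of $\mathfrak g\mathfrak m$ and $\mathfrak s\mathfrak m$ have the same image.*

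(b) *Every component of $S^2\mathfrak m$ other than $(27,90)$ and $(14,70)$ maps into the image of* (1).

(c) *The components $(27,1)$, $(27,14)$, $(14,21)$ and $(1,14)$ of $S^2\mathfrak m$ have the same images as the components of the same types in* (1). *Moreover, for a nonzero highest root vector $\xi\in\mathfrak g$,*
$$[X_{u_1},X_{u_2}]=\xi B.\tag{2}$$

*Proof.* An element $x\in O$ has square zero on the minuscule module $56=(V\otimes W)\oplus\Lambda^3_0W$. The traces of the two diagonal blocks of $x^2$ are therefore $(\mathfrak g\oplus\mathfrak s)$-invariant elements of $I$. They are independent: both are nonzero, and only the second vanishes on $\mathfrak g$. So $I$ contains a nonzero element $h=cC-c'C'$.

For $y\in\mathfrak m$, the ideal $I$ then contains
$$\tfrac12\operatorname{ad}(y)^2h=(c\Delta-c'\Delta')(y^2)+c\sum t_i\,[y,[y,t_i]]-c'\sum t'_j\,[y,[y,t'_j]].\tag{3}$$
An extremal weight vector of $\mathfrak m$ spans a weight space of $\mathfrak e_7$ for a Cartan subalgebra of $\mathfrak g\oplus\mathfrak s$. It is therefore a root vector of $\mathfrak e_7$. The same holds for long root vectors of $\mathfrak g$ and $\mathfrak s$.

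Take $y$ of highest weight and evaluate (3) at a lowest weight vector of $\mathfrak m$. This gives $c=c'$, so we may take $c=c'=1$. The relations $h$ and $\operatorname{ad}(y)h$ prove (a).

The kernel of $\Delta-\Delta'$ on $S^2\mathfrak m$ is $(27,90)+(14,70)+(1,1)$. The Killing form lies in $I$ and accounts for $(1,1)$. Thus (3) proves (b).

For (c), grade $\mathfrak e_7=\bigoplus_{i=-2}^2\mathfrak e(i)$ by the coroot of the highest root of $\mathfrak g$. Then $u_1\otimes J$ and $u_2\otimes J$ lie in $\mathfrak e(1)$. The orbit of a nonzero vector of $\mathfrak e(-2)$ under $\exp\mathfrak e(1)$ projects onto $\mathfrak e(-1)$. Hence $S(\langle u_1,u_2\rangle\otimes J)$ injects into $\mathcal R$.

It follows that the components $(27,*)$ and $(14,*)$ of $S^2\mathfrak m$ have nonzero image. Each of the first three types in (c) occurs once in (1), so (b) proves the assertion for them. It also proves (2).

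For $(1,14)$, it suffices to show that (3) has a nonzero component of this type in $S^2\mathfrak s$. For $y=u\otimes a$, the $S^2\mathfrak s$-part of (3) is a nonzero multiple of $(u,u)\operatorname{tr}([B,a]^2)$. Pair this quadratic form in $a$ with $\operatorname{tr}(Da^2)$, where $D\in J$. For $B=\operatorname{diag}(b_i,-b_i)$ and $D=\operatorname{diag}(d_i,d_i)$, summing over the weights of $J$ gives a nonzero multiple of
$$\sum_{i<j}(b_i^2+b_j^2)(d_i+d_j)=\sum_i d_ib_i^2 .$$
This is not identically zero. ∎

Filter $\mathcal R/\mathfrak g\mathcal R$ by the degree in $X$, and let $\mathcal G$ be the associated graded ring.

**Lemma 3.2.** *Over $\mathcal G$ we have the matrix identities*
$$X_uX_v=0,\qquad BX_u=X_uB,\qquad B^2X_u=0,\qquad B^4=0,\qquad \operatorname{tr}B^2=0.\tag{4}$$
*Put $P_u=BX_u$, a symmetric form on $W$. Then*
$$\sum_{\text{cyclic in }1,2,3}P_u(w,w_1)\,X_v(w_2,w_3)=0,\tag{5}$$
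*and the four-linear form $P_u\otimes P_v$ is totally symmetric.*

*Proof.* Work first modulo $\mathfrak g$. Lemma 3.1(a) gives $\operatorname{tr}B^2=0$ and $BX_u=X_uB$. Since $\operatorname{End}W=1+14+21$, parts (b) and (c) give constants $\alpha\ne0$ and $\beta$ with
$$X_uX_v=\alpha(u,v)B^2+\beta BX_{u\times v}.$$

Choose orthonormal $u,v,z$ with $z\perp u\times v$. Then $(u\times v)\times z=-u\times(v\times z)\neq0$ and $u\times(u\times v)=-v$. Apply associativity to $X_uX_vX_z$ and to $X_uX_uX_v$. By equivariance we get
$$\beta^2B^2X_v=0,\qquad(\alpha+\beta^2)B^2X_v=0$$
for all $v$. Thus $B^2X_v=0$, and $\alpha B^4=B^2X_u^2=0$. Passing to $\mathcal G$ gives (4).

Let $\Xi_{u,v}$ be the left side of (5). All its symplectic contractions vanish by (4). So it suffices to prove (5) when $w,w_1,w_2,w_3$ lie in a Lagrangian. Fix such vectors. For an operator $N$ and a self-adjoint operator $Y$, put
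$$\{N,Y\}=\sum_{\rm cyclic}N(w,w_1)\,Y(w_2,w_3).$$
A four-form vanishes on a Lagrangian, so
$$\{Y,Y'\}=-\{Y',Y\}\quad\text{for self-adjoint }Y,Y'.\tag{6}$$

Let $\omega$ be the symplectic form. For $Y\in J$ we have $Y\wedge Y=\omega\wedge(\frac14\operatorname{tr}Y^2-2Y^2)$, as one checks for diagonal $Y$. Evaluate this on $(Nw,w_1,w_2,w_3)$ and polarize:
$$\{YN,Y'\}+\{Y'N,Y\}=-\{N,\,YY'+Y'Y\}\qquad(Y,Y'\in J).\tag{7}$$

With $N=B$, this shows that $\Xi_{u,v}$ is alternating in $u,v$. It vanishes on $7\subset\Lambda^2V$ by Lemma 3.1(b). It remains to treat the generator $u_1\wedge u_2$ of $14$.

Work in $\mathcal R$. Put $x=X_{u_1}$, $y=X_{u_2}$ and $D=[x,y]$. By (7) and (6),
$$\{yx^2,y\}+\{xy^2,x\}=-\{x^2,y^2\}-\{y^2,x^2\}=0.$$
Hence
$$\Sigma:=\{Dx,y\}-\{Dy,x\}=\{xyx,y\}+\{yxy,x\}.$$
Next apply (7) with $Y=x$, $Y'=y$ and $N=xy+yx$. Its right side vanishes by (6), so $\{x^2y,y\}+\{y^2x,x\}=-\Sigma$. Therefore
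$$\{xD,y\}-\{yD,x\}=-2\Sigma=-2\bigl(\{Dx,y\}-\{Dy,x\}\bigr).$$
By (2), and since $\mathcal R$ is a domain, we may replace $D$ by $B$ in the two outer expressions. In $\mathcal G$ the result reads $3(\Xi_{u_1,u_2}-\Xi_{u_2,u_1})=0$. This proves (5).

Finally, replace $w_3$ by $Bw_3$ in (5) and use $B^2X_u=0$. This gives
$$P_u(w,w_1)P_v(w_2,w_3)=P_u(w,w_2)P_v(w_1,w_3),$$
which is the last assertion. ∎

## 4. Harmonics

Let $\mathcal N_m\subset V^{\otimes m}$ consist of the tensors killed by octonion multiplication of any two factors. For $F=\mathbb R$, put
$$\mathcal N_{r,s}=\mathcal N_{r+s}\cap\bigl((V^+)^{\otimes r}\otimes(V^-)^{\otimes s}\bigr).$$
Let $\langle\lambda\rangle$ denote the irreducible representation of the symmetric group attached to a partition $\lambda$.

**Lemma 4.1.** *With $\lambda$ running over partitions with at most two rows,*
$$\mathcal N_m=\bigoplus_{|\lambda|=m}\sigma_\lambda\otimes\langle\lambda\rangle,\qquad \mathcal N_{0,s}=\bigoplus_{|\lambda|=s}(s,\lambda_1-\lambda_2)\otimes\langle\lambda\rangle .$$
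*For $r>0$ we have $\mathcal N_{r,s}=(s,2r+s)$, with trivial action of $S_r\times S_s$. In each case the degree of every type equals the number of tensor factors.*

*Proof.* The first formula is due to Huang and Zhu [HZ]; here is a short proof. On $\mathcal N_2=27+14$ we have $\Delta=1+(12)$. So $C$ acts on $\mathcal N_m$ by
$$12m+2\sum_{i<j}\bigl(1+(ij)\bigr).$$
On $\mathcal N_3\cap\Lambda^3V$ this is $36$, which is not an eigenvalue of $C$ on $\Lambda^3V=1+7+27$. Thus only partitions with at most two rows occur.

On the $\langle\lambda\rangle$-isotypic part, $C$ is a scalar. Tensors in $u_1,u_2$ show that this part contains $\sigma_\lambda$. Every other constituent of the Schur module $S_\lambda V$ has a lower highest weight, and hence a smaller Casimir eigenvalue.

For the other formulas, the kernels of multiplication on $V^+\otimes V^+$, $V^+\otimes V^-$ and $V^-\otimes V^-$ are $(0,4)$, $(1,3)$ and $(2,2)+(2,0)$. So the condition is symmetry in all indices of the long $\mathrm{SL}_2$ and, when $r>0$, in all indices of the short one. ∎

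**Proposition 4.2.** *Every $K$-type in the degree $m$ part of $R/\mathfrak p'R$ has degree at least $m$.*

*Proof.* Filter $R/\mathfrak p'R$ by the degree in $A$ and pass to the graded ring. By Lemma 3.1, in this ring:

- $A\otimes A$ takes values in the Cartan product $77$;
- $A\otimes X^a$ takes values in the Cartan product $64$;
- $X^a\otimes X^b$ takes values in $\mathcal N_2$.

Embed $\mathfrak g$ in $\Lambda^2V$, with highest weight vector $u_1\wedge u_2$. The two Cartan products are generated by tensors in $u_1,u_2$, so they lie in $\mathcal N_4$ and $\mathcal N_3$. Consequently
$$A^{\otimes k}\otimes X^{a_1}\otimes\dots\otimes X^{a_{m-k}}$$
takes values in $\mathcal N_{m+k}$. The coefficients of these tensors span the degree $m$ part. Lemma 4.1 now proves the claim for $F=\mathbb C$.

For $F=\mathbb R$, choose each $a_i$ in $J^+$ or $J^-$, and note that $A\in V^+\wedge V^-$. We check that the component of the tensor in each $V^\pm\otimes\dots\otimes V^\pm$ again lies in $\mathcal N_{m+k}$.

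If two slots come from different factors, their signs are determined by those of the remaining slots, so different components cannot cancel. If they come from the same $A$, its two components have the same product, because $V^+$ and $V^-$ anticommute. Both products then vanish. Now apply Lemma 4.1. ∎

We next use classical invariant theory for the group $\Gamma$ defined as follows:

- $\Gamma=\mathrm{Sp}(W)$ in case $(7,\mathbb C)$;
- $\Gamma=\mathrm{GL}(L)$ in cases $(7,\mathbb R)$ and $(6,\mathbb C)$;
- $\Gamma=\mathrm O(L)$ in case $(6,\mathbb R)$.

It maps onto the identity component of $K'$. A tensor is *traceless* if all its $\Gamma$-invariant contractions vanish. By Weyl's construction, $\tau(\sigma)|_\Gamma$ is realized in traceless tensors with $2\deg\sigma$ indices.

Let $e_1,e_2,e_3$ be a basis of $L$, put $f=e_3^*$, and let $L_0=\langle e_1,e_2,f\rangle$, a Lagrangian. For $\mathrm{Sp}(W)$ and a suitable Borel subgroup, the traceless highest weight tensors are the $\mathrm{GL}(L_0)$-highest weight tensors on $L_0$. For $\mathrm{GL}(L)$, those whose weight satisfies $\tau_2\ge0\ge\tau_3$ are the $\mathrm{GL}_2\times \mathrm{GL}_1$-highest weight tensors on $L_0$.

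**Proposition 4.3.** *Let $H=R/(\mathfrak p+\mathfrak p')R$. Then $H_d$ embeds in $\bigoplus\sigma\boxtimes\tau(\sigma)$, where $\sigma$ runs over the types of degree $d$ for which $\tau(\sigma)$ is defined.*

*Proof.* The listed types are self-dual, so we may consider $H_d^*\subset S^d(\mathfrak q)$. In $H$ we have $X^aX^b=0$ and $X_uX_v=0$, by Lemma 3.1(b). So a tensor in $H_d^*$ lies in $\mathcal N_d$ in its $V$-indices and is traceless in its other indices.

For $F=\mathbb R$ this holds separately for each sign component. Indeed, either kind of multiplication leaves untouched the other tensor factors, which record the signs.

By Lemma 4.1, a $K$-type $\sigma$ in $H_d^*$ has degree $d$ and determines a pair $(r,\lambda)$. Here $r=0$ if $F=\mathbb C$, and $\lambda=(d-r)$ if $r>0$. The multiplicity space of $\sigma$ lies in the traceless part of
$$S^r(J^-)\otimes S_\lambda(J^+).$$

If $\Gamma=\mathrm{Sp}(W)$, the highest weight vectors lie in $S_\lambda(\Lambda^2L_0)$. This is irreducible under $\mathrm{GL}(L_0)$, of highest weight $(\lambda_1+\lambda_2,\lambda_1,\lambda_2)$.

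If $\Gamma=\mathrm{GL}(L)$, the outer involution lets us assume $\tau_2\ge0$. A type with $\tau_3>0$ would lie in $S^r(\Lambda^2L)$, which is impossible. So the highest weight vectors lie in
$$(e_1\wedge e_2)^r\otimes S_\lambda\langle e_1\wedge f,\ e_2\wedge f\rangle .$$
There is just one up to scalars, of weight $(r+\lambda_1,r+\lambda_2,-|\lambda|)$. It generates $\tau(\sigma)$.

If $\Gamma=\mathrm O(L)$, traceless tensors with $2d$ indices have shape $(2d)$ or $(2d-1,1)$. Count these two $\mathrm{GL}(L)$-weights in $S^r(\Lambda^2L)\otimes S_\lambda(S^2L)$. The first shape occurs only for $(r,\lambda)=(0,(d))$. The second occurs only for $(0,(d-1,1))$ and $(1,(d-1))$. Each multiplicity is one, and $\vartheta$ acts by $(-1)^r$. ∎

Square brackets after a module denote an isotypic component.

**Proposition 4.4.** *Let $\tau=\tau(\sigma)$ and $d=\deg\sigma$. For $m>d$,*
$$R_m[\tau]\subset\mathfrak pR_{m-1}+S(\mathfrak p')R_{<d}.$$

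*Proof.* Grade $R/\mathfrak pR$ using the filtration by degree in $X$. The result is a quotient of $\mathcal G$. We must show that $\tau$ does not occur in it with $X$-degree at least $d$ and total degree greater than $d$.

For $F=\mathbb R$, take every subscript $u$ in $V^+$ or $V^-$. When $\Gamma\ne\mathrm{Sp}(W)$, each of $B,X_u$ is then block diagonal or block antidiagonal. So products of blocks are blocks of words in $B$ and the $X_u$.

By the first fundamental theorem for $\Gamma$ (see [P]), a covariant of type $\tau$ is a combination of tensor products of $d$ nonempty words, or blocks of words. The coefficients are polynomials in traces of words or blocks. Empty words do not occur, since $\tau$ is traceless. By (4), the only nonzero words are
$$B,\quad B^2,\quad B^3,\quad X_u,\quad P_u .$$

For $n=7$ all the traces vanish. This follows from $\operatorname{tr}B^2=\operatorname{tr}X_u=0$, from the vanishing of odd traces on $\mathfrak s$, and from the orthogonality of symmetric and alternating tensors.

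For $n=6$, let $b,x_u$ be the blocks acting on $L$. Equation (2), on the minimal orbit of $\mathfrak e_6$, gives $\operatorname{tr}(bx_u)=0$. The only remaining trace is $\operatorname{tr}b^3$. By Cayley–Hamilton $b^3$ is scalar, so (4) shows that $\operatorname{tr}b^3$ kills everything of positive degree. It transforms by the sign character of $K'$, which is not of the form $\tau(\sigma)$.

We may therefore ignore traces. The $X$-degree is then at most $d$. It remains to exclude $\tau$ from products of $k\ge1$ factors $P$ and $d-k$ factors $X$.

*Case $\Gamma=\mathrm{Sp}(W)$.* Restrict the forms to $L_0$, and identify $\Lambda^2L_0$ with $L_0^*\otimes\det$. By total symmetry, the coefficients of the product span a quotient of
$$S^{2k}L_0\otimes(L_0^*\otimes\det)^{\otimes(d-k)}.$$
By (5), all contractions between $L_0$ and $L_0^*$ vanish. Every highest weight therefore has first coordinate $d+k$. But that of $\tau$ is $d$.

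*Case $\Gamma=\mathrm{GL}(L)$.* For $a,b\in\{1,2\}$, the entries on $L_0$ are
$$\begin{gathered}y=X_v(e_1,e_2),\qquad z_a=X_v(e_a,f),\\ Q_{ab}=P_u(e_a,e_b),\qquad Q'=P_u(f,f),\qquad t_a=P_u(e_a,f).\end{gathered}$$
For each $v$, either $y=0$ or $z=0$. For each $u$, either $t=0$ or $Q=Q'=0$. Hence Lemma 3.2 gives, for all choices of subscripts,
$$tt=tQ=tQ'=QQ'=ty=Q'y=0,\qquad Q_{a1}z_2=Q_{a2}z_1,\qquad t_1z_2=t_2z_1 .$$
Three kinds of product remain.

- The product $Q^ky^rz^s$ is symmetric in all indices of the factors $Q$ and $z$. Its highest weight has first coordinate $2k+r+s=d+k$.
- The product $Q'^kz^{d-k}$ has last weight coordinate $-d-k$.
- The product $tz^{d-1}$ is totally symmetric. Its highest weight vector $t_1z_1\cdots z_1$ has weight $(d,0,-d)$.

The first two are excluded, because all coordinates of $\tau$ have absolute value at most $d$.

For the third, use the outer element of $K'$ exchanging $e_i$ and $e_{4-i}^*$. It acts on $t_1$ and $z_1$ with opposite signs, because $P$ is symmetric and $X$ is alternating. So we obtain the extension of $(d,0,-d)$ that does not occur in $S^d(J_0)$. This is not $\tau$.

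*Case $\Gamma=\mathrm O(L)$.* The forms $P_u$ and $X_v$ vanish on $L$ and on $L^*$. Total symmetry therefore gives $P_u\otimes P_v=0$, so $k=1$. By (5), $(bx_u)_{ij}(x_v)_{i'j'}$ is symmetric in $j,j'$. Each of the matrices $bx_u$ and $x_v$ is symmetric or skew.

If $d\ge2$, these conditions force the whole product to be totally symmetric. All the $x$'s are then symmetric. Since $\vartheta b=-b$, the type is $[2d]^-$. If $d=1$, the type of $bx_u$ is $[2]^-$ or $[1]^+$. None of these is $\tau$. ∎

## 5. Proof of Theorem A

Let $U,U'$ be the complexified enveloping algebras of $G,G'$. Let $\mathcal H,\mathcal H'$ be the Hecke algebras of the corresponding Harish-Chandra pairs. Fix $\sigma$ of degree $d$, and put
$$\overline\Omega=\Omega/UU'\Omega_{d-1},$$
where $\Omega_m$ denotes the filtration of $\Omega$. The image of $\Omega_d$ in $\overline\Omega$ is a quotient of $H_d$.

Proposition 4.2 and induction on the filtration give $\Omega[\sigma]=U'\Omega_d[\sigma]$. So $\overline\Omega[\sigma]=0$ if $\tau(\sigma)$ is undefined.

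Otherwise put $\tau=\tau(\sigma)$. Proposition 4.4 shows in the same way that the image of $\Omega_d[\tau]$ generates $\overline\Omega[\tau]$ over $U$. By Proposition 4.3 and the injectivity of $\sigma\mapsto\tau(\sigma)$, the spaces $\Omega_d[\sigma]$ and $\Omega_d[\tau]$ have the same image in $\overline\Omega$. This image is $\sigma\boxtimes\tau$ or $0$.

Let $\eta\in\mathcal H$ and $\eta'\in\mathcal H'$ be rank one idempotents attached to $\sigma$ and $\tau$. Put
$$\mathcal A=\eta\mathcal H\eta,\qquad \mathcal A'=\eta'\mathcal H'\eta',\qquad \mathcal M=\eta\eta'\overline\Omega .$$
Recall that an irreducible $\pi$ containing $\sigma$ is determined by the simple finite-dimensional $\mathcal A$-module $\eta\pi$.

We have shown that there is a vector $v\in\mathcal M$ with
$$\eta\overline\Omega=\mathcal H'v,\qquad \eta'\overline\Omega=\mathcal Hv,\qquad \mathcal M=\mathcal Av=\mathcal A'v.\tag{8}$$
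An element of $\mathcal A$ that kills $v$ kills all of $\mathcal M$. Thus $\mathcal M$ is identified with a quotient algebra $\overline{\mathcal A}$ of $\mathcal A$, and $\mathcal A'$ acts through all right multiplications. Consequently:

$(*)$ *For a simple finite-dimensional $\mathcal A$-module $E$, the maximal $E$-isotypic quotient of $\mathcal M$ is either $0$ or $E\otimes E^*$, with $E^*$ simple over $\mathcal A'$. The same holds with the two algebras interchanged.*

Now let $\pi$ be an irreducible representation of $G$ with $\Theta(\pi)\ne0$. Let $\sigma$ have minimal degree $d$ in $\pi$. Let $m$ be least such that $\Omega_m$ has nonzero image in $\pi\boxtimes\Theta(\pi)$. That image is a quotient of $H_m$, so $\pi$ contains a type of degree $m$. Hence $m\ge d$, and $\pi\boxtimes\Theta(\pi)$ is a quotient of $\overline\Omega$. In particular $\tau(\sigma)$ is defined.

By (8), $\eta'\Theta(\pi)$ generates $\Theta(\pi)$. By $(*)$, it is a simple $\mathcal A'$-module of dimension $\dim\eta\pi$. Every proper submodule of $\Theta(\pi)$ is therefore killed by $\eta'$. So there is a unique maximal submodule, and it contains no copy of $\tau$.

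Moreover, $\Theta(\pi)$ is generated by a finite-dimensional space stable under the centre of $U'$. It has finite length by Harish-Chandra's finiteness theorem. This proves (2), and (1) for $G$.

For an irreducible $\pi'$ of $G'$ with $\Theta(\pi')\neq0$, the same argument with $H_m$ shows that $\pi'$ contains some $\tau(\sigma)$. Choose one with $\deg\sigma$ minimal. Then $\Theta(\pi')\boxtimes\pi'$ is a quotient of $\overline\Omega$, and the rest of the proof is symmetric. ∎

We record a criterion for later use.

**Lemma 5.1.** *Let $\pi,\pi'$ be irreducible. Suppose that $\sigma$ has minimal degree in $\pi$ and that $\pi'$ contains $\tau(\sigma)$. Then $\theta(\pi)=\pi'$ if and only if $\eta\pi\otimes\eta'\pi'$ is a quotient of $\mathcal M$. Also, $\Theta(\pi)\ne0$ as soon as $\eta\pi$ is an $\mathcal A$-quotient of $\mathcal M$.*

*Proof.* Suppose $\mathcal M/\mathcal M_0\cong\eta\pi$. Then $\mathcal H\mathcal M/\mathcal H\mathcal M_0$ has $\pi$ as a quotient. By (8), $\mathcal H\mathcal M=\eta'\overline\Omega$, which is a direct summand of $\overline\Omega$ as a representation of $G$. So $\Theta(\pi)\ne0$. The rest follows from $(*)$ and the proof above. ∎

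## 6. Translation

From now on $n=7$. The map $\iota$ identifies the weight lattice of $G_2$ isometrically with
$$\{m\in\mathbb Z^3: m_1+m_2+m_3=0\}$$
inside that of $C_3$. The short roots are the $\varepsilon_i-\varepsilon_j$, and the coroots of the long roots are the functions $\pm m_i$. Every coroot of $C_3$ restricts to a coroot of $G_2$. So $\iota$ preserves regularity and maps integral Weyl chambers into integral Weyl chambers.

Let $\mathcal U$ be the quotient of $U(\mathfrak e_7)$ by the Joseph ideal. By [HPS, Li2], the centre of $U(\mathfrak s)$ maps into $\mathcal U$ through the homomorphism to the centre of $U(\mathfrak g)$ defined by $\iota$. Thus if $\pi$ has infinitesimal character $\chi$, then $\Theta(\pi)$ has infinitesimal character $\iota\chi$. Also $C=C'$ in $\mathcal U$, since $|\rho|^2=14$ for both algebras.

For $F=\mathbb C$, everything in this section refers to the holomorphic copy of $\mathfrak e_7$ and to the holomorphic representations $V$ and $J$.

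Normalize the invariant form on $\mathfrak e_7$ so that roots have square length $6$. Then the $t_i$ are orthonormal. Write the restriction of this form to $\mathfrak m$ as a product of forms on $V$ and $J$.

The action of $\mathfrak m$ gives equivariant maps
$$V\otimes\Omega\longrightarrow J\otimes\Omega\longrightarrow V\otimes\Omega .$$
Their composite is the element $\Phi\in\operatorname{End}V\otimes\mathcal U$ with
$$(\Phi u,v)=\sum_a(v\otimes a)(u\otimes a),$$
where $a$ runs over an orthonormal basis of $J$. We now regard $\Delta$ as an element of $\operatorname{End}V\otimes\mathcal U$.

**Lemma 6.1.** $\ \Phi=-\Delta^2-13\Delta+\tfrac12C-36$.

*Proof.* Invariance of the form gives
$$\sum_a[u\otimes a,v\otimes a]=14\sum_i(t_iu,v)t_i=14(\Delta u,v).\tag{9}$$
Take $u$ isotropic and sum (3) over $y=u\otimes a$. The result has type $(27,1)$, so the last sum in (3) contributes nothing. The first term gives $14\sum_a(u\otimes a)^2$. By (9), the second gives $14(\Delta^2u,u)$.

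Together with Lemma 3.1, this shows that the symbol of $\Phi+\Delta^2$ is a multiple of $C$. By invariance,
$$\Phi=-\Delta^2+\kappa\Delta+z,\qquad \kappa\in\mathbb C,\quad z\in\mathbb C+\mathbb CC.$$

By (9), $(\Phi u,v)-(\Phi v,u)=-14(\Delta u,v)$. Since $C=24$ on $\mathfrak g$, we have $(\Delta^2u,v)-(\Delta^2v,u)=-12(\Delta u,v)$. So $12+2\kappa=-14$, and $\kappa=-13$.

The Joseph ideal has infinitesimal character $\rho-\omega_4$. The Casimir of $\mathfrak e_7$ therefore equals $3(12-96)=-252$ in $\mathcal U$. This Casimir is $C+\frac32C'+\operatorname{tr}_V\Phi$. Since $\operatorname{tr}_V\Delta^2=6C$, we get
$$7z-6C=-252-\tfrac52C,$$
so $z=\frac12C-36$. ∎

Let $\chi$ be regular. Let $\mu=\varepsilon_i-\varepsilon_j$ be a short root such that $\chi-\mu$ lies in the closed integral chamber of $\chi$. On modules with infinitesimal characters $\chi$ and $\iota\chi$, define the translation functors
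$$\Psi=(V\otimes\,\cdot\,)_{\chi-\mu},\qquad \Psi'=(J\otimes\,\cdot\,)_{\iota(\chi-\mu)} .$$
We use their standard properties [Z; V, Ch. 7]. They are exact and send an irreducible module to an irreducible module or to zero. They are injective on the irreducible modules that they do not kill. On standard modules and discrete series they shift the parameter.

**Proposition 6.2.** *Let $\pi,\pi'$ be irreducible, with infinitesimal characters $\chi,\iota\chi$. Suppose that $\Psi\pi\neq0$ and $\theta(\Psi\pi)=\Psi'\pi'\ne0$. Suppose also that $\pi'$ contains $\tau(\sigma)$ for some $\sigma$ of minimal degree in $\pi$. Then $\theta(\pi)=\pi'$.*

*Proof.* Adjunction gives a surjection $V\otimes\Psi\pi\to\pi$. Hence there is a surjection
$$\psi:V\otimes\Omega\to\pi\boxtimes\Psi'\pi'.$$
Put $t=(\chi,\mu)$. Comparing Casimir eigenvalues gives $\psi\Delta=(t-7)\psi$ and $\psi\,(1\otimes C)=(|\chi|^2-2t-12)\psi$. By Lemma 6.1,
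$$\psi\Phi=\bigl(\tfrac12|\chi|^2-t^2\bigr)\psi=3\chi_i\chi_j\,\psi .$$
This is nonzero because $\chi$ is regular.

Since $\Phi$ factors through $J\otimes\Omega$, we obtain a nonzero map $J\otimes\Theta(\pi)\to\Psi'\pi'$. By the properties of $\Psi'$, the module $\pi'$ is a composition factor of $\Theta(\pi)$. By Theorem A(2), the only factor containing $\tau(\sigma)$ is $\theta(\pi)$. ∎

## 7. Proof of Theorem B

### 7.1. Standard modules

Write $I(\delta)$ for the module obtained by normalized induction from an essentially discrete series $\delta$ of a Levi subgroup $M$. We use the following parts of Vogan's theory, for $G$ and for $G'$.

**(V1)** The lowest $K$-types of $I(\delta)$ are those minimizing $|\sigma+2\rho_c|$. They have multiplicity one. An irreducible subquotient containing one has the Langlands parameter of $\delta$. Every irreducible representation, with any of its lowest $K$-types, arises in this way [V, Ch. 6]. If all integral roots belong to $M$, then $I(\delta)$ is irreducible [SV].

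**(V2)** Let $F=\mathbb R$, and use a compact Cartan subgroup. Choose a closed chamber containing $\sigma+2\rho_c$, with half-sum $\rho$. Let $\lambda_a(\sigma)$ be the point of this chamber nearest to $\sigma+2\rho_c-\rho$. A type $\sigma$ of $I(\delta)$ is lowest exactly when $|\lambda_a(\sigma)|$ equals the length of the discrete parameter of $\delta$ [V, Chs. 5–6; C].

**(V3)** An irreducible tempered representation with real infinitesimal character has a unique lowest $K$-type, and is determined by it [V′].

If $M\ne G$, there are three possibilities for $M$, and we attach to each a Levi subgroup $M'$ of $G'$.

- $M=T$ is a split maximal torus, and $M'$ is a split maximal torus.
- $F=\mathbb R$ and $M\cong\mathrm{GL}_2(\mathbb R)$ has the short root $\varepsilon_1-\varepsilon_2$. Then $M'$ has the same root.
- $F=\mathbb R$ and $M\cong\mathrm{GL}_2(\mathbb R)$ has the long root $\varepsilon_1+\varepsilon_2-2\varepsilon_3$. Then $M'$ has the roots $\varepsilon_1+\varepsilon_2$ and $-2\varepsilon_3$.

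In the last two cases $\delta$ is a twist of the discrete series $D_k$ of weight $k\ge2$.

Let $\delta'$ be the representation of $M'$ with parameter $\iota\circ\phi_\delta$. In the first two cases it is the pullback of $\delta$ along the natural map $M'\to M$. In the third it is a twist of $D_k\boxtimes D_k$. The discrete parameters of $\delta$ and $\delta'$ have equal length.

For $F=\mathbb R$, put
$$j(p,q)=\Bigl(\frac{p+q}2,\frac{|p-q|}2,-p\Bigr).$$
On each of the half-planes $p\ge q$ and $p\le q$, this is a Weyl conjugate of $\iota$. It maps the three $K$-dominant chambers of $G$ into chambers of $G'$, taking
$$\rho=(3,1),\ (2,4),\ (1,5)\quad\text{to}\quad\rho'=(2,1,-3),\ (3,1,-2),\ (3,2,-1).$$
It also takes $2\rho_c=(2,2)$ to $2\rho_c'=(2,0,-2)$.

Under $\iota$, each simple root of $G_2$ becomes a sum of simple roots of $C_3$, all of which vanish on the image of its wall. So $\iota$ commutes with the nearest-point projections to chambers. It follows that
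$$\lambda_a(\tau(\sigma))=j(\lambda_a(\sigma)).\tag{10}$$

**Lemma 7.1.** *Let $M\neq G$, and let $\sigma$ be a lowest $K$-type of $I(\delta)$. Then $\sigma$ has minimal degree in $I(\delta)$, and $\tau(\sigma)$ is a lowest $K'$-type of $I(\delta')$.*

*Proof.* Let $F=\mathbb C$, and let $m$ be the restriction of $\delta$ to the compact torus. The types of $I(\delta)$ are those having $m$ as a weight, and $\sigma$ has extremal weight $m$. The degree of a type is the largest absolute value of a coordinate of one of its weights. Also $\tau(\sigma)$ has extremal weight $\iota m$. Both assertions follow.

Now let $F=\mathbb R$. The square norm $|\sigma+2\rho_c|^2$ is proportional to
$$3(p+2)^2+(q+2)^2=\tfrac14\bigl((3p+q+8)^2+3(p-q)^2\bigr).$$
The largest weight of $\mathrm{SO}(2)\subset M$ on $(p,q)$ is $(3p+q)/2$ for the short Levi and $(p+q)/2$ for the long one. By Frobenius reciprocity, this weight is at least $k$ for every type of $I(\delta)$. Every type for which it equals $k$ occurs. Minimizing the norm gives the lowest types:

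- for the short Levi, $(l,l)$ if $k=2l$, and $(l-1,l+1)$ and $(l,l-2)$ if $k=2l-1$;
- for the long Levi, the $(p,2k-p)$ with $|2p-k+2|\le1$.

Their degrees are $\lceil k/2\rceil$ and $k$. These are minimal, because $\deg(p,q)$ is at least $(3p+q)/4$ and at least $(p+q)/2$.

For $M=T$, the lowest type is $(0,0)$ or $(0,2)$, and it clearly has minimal degree. We include these in the short case, with $k=0$ and $k=1$.

By (10) and (V2), it remains to show that $\tau(\sigma)$ occurs in $I(\delta')$.

In the long case, $\tau(\sigma)$ is induced from the $\mathrm U(3)$-type $(k,k-p,-p)$. Its restriction to $\mathrm U(1)\times \mathrm U(2)$ contains $k\boxtimes(k-p,-p)$. Hence it contains the weight $(k,k)$ of $\mathrm U(1)\times\mathrm{SO}(2)$, and Frobenius reciprocity applies.

In the short case, $I(\delta')$ is induced from the Siegel Levi $\mathrm{GL}_3(\mathbb R)$. The inducing representation is $\operatorname{Ind}_M^{\mathrm{PGL}_3(\mathbb R)}\delta$, which contains the $\mathrm{SO}(3)$-type $[k]$. So we need a copy of $[k]$ in $\tau(\sigma)$ fixed by the central element $c=-1$ of this Levi. The element $c$ acts on $\mathrm U(3)$ by complex conjugation.

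The $\mathrm U(3)$-type $(\tau_1,\tau_2,\tau_3)$ contains $[\tau_1-\tau_3]$, which here is $[k]$. For odd $k$, $\tau(\sigma)$ is induced, so both signs of $c$ occur. For $k=2l$, view $J_0$ as the complexified traceless Hermitian matrices. Then $c$ fixes the symmetric ones, which form $[2]$. Hence it fixes $[2l]\subset S^l(J_0)$. ∎

### 7.2. Completion of the proof

**Step 1: spherical representations.** For $F=\mathbb R$, Loke and Savin prove
$$\Omega^{K'}\cong U(\mathfrak g)\otimes_{U(\mathfrak k)}\mathbb C$$
in [LS2, Proposition 4.3]. So every spherical $\pi$ occurs, and the centre $Z(\mathfrak g)$ injects into $\mathcal U$.

For $F=\mathbb C$, the module $\Omega$ is the bimodule $\mathcal U$. For trivial $\sigma$ we have $\mathcal A=Z(\mathfrak g)$, so $\mathcal M$ is free of rank one over $\mathcal A$. Every spherical $\pi$ occurs, by Lemma 5.1.

In both cases $\theta(\pi)$ is spherical by Theorem A, and it is determined by its infinitesimal character.

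**Step 2: specialization.** Let $M\ne G$, and consider the unramified twists $\delta_\nu$. Call $\nu$ *general* if no root outside $M$ is integral. Such $\nu$ are Zariski dense, and for them $I(\delta_\nu)$ and $I(\delta'_\nu)$ are irreducible. We claim that Theorem B holds for the whole family once
$$\theta(I(\delta_\nu))=I(\delta'_\nu)\quad\text{for general }\nu.\tag{11}$$

Fix a lowest type $\sigma$. By Lemma 7.1, the space $\eta I(\delta_\nu)\otimes\eta'I(\delta'_\nu)$ is a line. The algebra $\mathcal A\otimes\mathcal A'$ acts on it by a character that is polynomial in $\nu$. By (11) and Lemma 5.1, this character kills the annihilator of the cyclic vector $v\in\mathcal M$ for general $\nu$. It therefore does so for all $\nu$.

By Lemma 5.1 again, the subquotient of $I(\delta_\nu)$ containing $\sigma$ lifts to the subquotient of $I(\delta'_\nu)$ containing $\tau(\sigma)$. The claim follows from (V1).

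**Step 3: principal series.** Let $M=T$, and let $\delta$ be general. For every short root $\mu$,
$$\Psi I(\delta)=I(\delta\mu^{-1}),\qquad \Psi'I(\delta')=I\bigl((\delta\mu^{-1})'\bigr).$$
The short roots generate the characters of $T$ modulo unramified characters. Starting from Step 1, Proposition 6.2 and Lemma 7.1 prove (11) for all $\delta$. With Step 2, this completes the proof for $F=\mathbb C$.

**Step 4: the Levi subgroups $\mathrm{GL}_2(\mathbb R)$.** Let $\delta$ be a general twist of $D_k$. Let $\alpha$ be the root of $M$ with $\langle\chi,\alpha^\vee\rangle=k-1$. Choose a short root $\mu$ with $\langle\mu,\alpha^\vee\rangle=1$.

Then $\Psi I(\delta)=I(\delta_1)$ for a general twist $\delta_1$ of $D_{k-1}$. The parameter on $G'$ is shifted by the same weight $\iota\mu$, so $\Psi'I(\delta')=I(\delta_1')$.

For $k=2$, the representation $D_1$ is an irreducible principal series of $\mathrm{GL}_2(\mathbb R)$. The two translates are then irreducible principal series with parameters related by $\iota$. They correspond by Steps 2 and 3.

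Proposition 6.2, Lemma 7.1 and induction on $k$ now prove (11). By Step 2, Theorem B holds for every $\pi$ outside the discrete series.

**Step 5: discrete series.** Fix a $K$-dominant chamber, with highest root $\beta$. For integral $\chi$ in its closure, let $\pi_\chi$ be the corresponding discrete series or limit of discrete series. Let $\pi'_\chi$ be the one of $G'$ with parameter $j(\chi)$ in the chamber of $\rho'$. When nonzero, they have lowest types $\sigma=\chi+\rho-2\rho_c$ and $\tau(\sigma)$, by the properties of $j$.

The coroot $\beta^\vee$ is $p$ in the first chamber and $(p+q)/2$ in the others. So $\deg\sigma=\langle\sigma,\beta^\vee\rangle$. Every type of $\pi_\chi$ is obtained from $\sigma$ by adding positive roots. Hence $\sigma$ has minimal degree.

We prove $\theta(\pi_\chi)=\pi'_\chi$ for regular $\chi$ by induction on $\langle\chi,\beta^\vee\rangle$. Let $\omega_1,\omega_2$ be the short and long fundamental weights. At least one simple root is noncompact. Put $\mu=\omega_1$ if the short one is noncompact, and $\mu=\omega_2-\omega_1$ otherwise.

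Then $\mu$ is a short root, $\langle\mu,\beta^\vee\rangle=1$, and $\chi-\mu$ is dominant. It is orthogonal to no compact simple root. The list of the $\rho'$ shows that the same holds for $j(\chi-\mu)$. Thus
$$\Psi\pi_\chi=\pi_{\chi-\mu}\ne0,\qquad\Psi'\pi'_\chi=\pi'_{\chi-\mu}\neq0 .$$

If $\chi-\mu$ is regular, these correspond by induction. If it is singular, Step 4 applies to $\pi_{\chi-\mu}$. Its lift is tempered, has real infinitesimal character, and has the same lowest type as $\pi'_{\chi-\mu}$. They correspond by (V3).

Proposition 6.2 now gives $\theta(\pi_\chi)=\pi'_\chi$. This is a discrete series with infinitesimal character $\iota\chi$, so its parameter is $\iota\circ\phi$. Theorem B is proved. ∎
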